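# Almost flat manifolds bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Farrell–Zdravkovska and Yau that every almost flat manifold is the boundary of a compact manifold. More generally, every closed smooth aspherical manifold of positive dimension with virtually solvable fundamental group bounds. With a theorem of Ontaneda, it follows that every almost flat manifold is the cusp cross-section of a one-cusped, finite-volume manifold of pinched negative curvature. We also answer the two bordism problems of Davis and Fang. In particular, using Miatello and Podestá's count of harmonic spinors, we construct flat spin manifolds that are not spin boundaries for any spin structure.

## 1. Introduction

A closed connected manifold is *almost flat* if it carries metrics of diameter at most 1 with arbitrarily small sectional curvature. We always assume that its dimension is positive.

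By an *infra-solvmanifold* we mean a quotient $M=\Gamma\backslash G$, where $G\ne1$ is a connected, simply connected solvable Lie group, $F\le \operatorname{Aut}(G)$ is finite, and $\Gamma\le G\rtimes F$ is a torsion-free discrete cocompact subgroup mapping onto $F$. We call $F$ the *holonomy group* and the induced map $h\colon M\to BF$ the *holonomy map*. By Gromov [Gr] and Ruh [Ru], every almost flat manifold is diffeomorphic to such a quotient with $G$ nilpotent.

### Previous results

Hamrick and Royster [HR] proved in 1982 that every closed flat manifold bounds. Farrell and Zdravkovska [FZ], and independently Yau [Y], conjectured that every almost flat manifold bounds. The conjecture was known in the following cases:

* $F$ has order 2, or acts faithfully on the centre of $G$ (Farrell–Zdravkovska [FZ]);
* the Sylow 2-subgroup of $F$ is cyclic or generalized quaternion (Davis–Fang [DF], extending Upadhyay [U]);
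* $M$ is $\mathrm{spin}^c$ (Han–Huang–Zhang [HHZ]).

Davis and Fang noted that even the case $F=(\mathbb Z/2)^2$ was open. They also posed two further problems.

(a) Does every almost flat spin manifold bound a spin manifold, after possibly changing the spin structure?

(b) Is the bordism class of the holonomy map trivial?

### New results

**Theorem A.** *Every closed smooth aspherical manifold of positive dimension with virtually solvable fundamental group is the boundary of a compact smooth manifold. In particular, every almost flat manifold bounds.*

We deduce this from a more precise statement.

**Theorem B.** *Let $M$ be an $n$-dimensional infra-solvmanifold with holonomy map $h\colon M\to BF$. Then $h_*[M]=0$ in $H_n(BF;\mathbb Z/2)$, and $h$ extends over a compact manifold with boundary $M$. If $M$ is oriented, then $M$ also bounds an oriented manifold.*

So Problem (b) has a positive answer in unoriented bordism. In oriented bordism the answer is negative (Proposition 5.1).

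Ontaneda [O, Theorem A] proved that an almost flat manifold which bounds also bounds geometrically, in the sense of the next statement. Theorem A therefore settles a second conjecture of [FZ].

**Corollary C.** *For every almost flat manifold $M$ there is a complete finite-volume Riemannian manifold of pinched negative curvature with exactly one cusp, diffeomorphic to $M\times[0,\infty)$.*

The constant-curvature analogue for flat $M$ is false, because of an eta invariant obstruction found by Long and Reid [LR].

Our last theorem answers Problem (a).

**Theorem D.** *For every $n\ge 9$ with $n\equiv1,2\pmod 8$, there is a closed flat spin $n$-manifold which is not a spin boundary for any of its spin structures.*

No other dimensions are possible. For $n\le2$, the circle and the torus have bounding spin structures. For $n\not\equiv 1,2\pmod 8$, spin bordism is detected by Stiefel–Whitney and Pontryagin numbers [ABP]. These vanish for almost flat spin manifolds, by [HHZ] or by Theorem B.

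### Method

The proofs in [HR, FZ, U, DF] use involutions given by translations in the centre of $G$. The difficulty is that the holonomy need not act faithfully on the centre.

We instead prove a statement about all fixed sets of commuting involutions, by an induction in which the ambient manifold is allowed to change. Given such a fixed set $Y$, we choose mutually commuting subspaces $U_1,\dots,U_k$ of the Lie algebra. They need not be central or abelian. We then form the manifold of configurations
$$\big(y\,e^{\pm u_1}\cdots e^{\pm u_k}\big),\qquad y\in Y,\ u_i\in U_i .$$
Changing signs gives $k$ new involutions. Localizing at each in turn shows that a nonzero characteristic number would force an element of the holonomy group to have a fixed point.

The use of commuting involutions goes back to Conner–Floyd [CF] and Hamrick–Royster [HR]. The choice of the $U_i$ uses a Lie algebra version of Thompson's $A\times B$ lemma. The final shortest-cycle argument is of the kind familiar from the relation between real Bott manifolds and acyclic digraphs [CMO].

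## 2. The setting and two lemmas

In Sections 2–4, homology and cohomology have coefficients in $\mathbb F_2$. We write $Z_C(c)$ for the centralizer of $c$ in $C$.

If a finite group $C$ acts freely on a closed manifold $W$, possibly empty or disconnected, we write
$$\langle W\rangle_C\in H_{\dim W}(BC)$$
for the image of $[W/C]$ under the classifying map of $W\to W/C$.

### Localization

The first lemma is a consequence of the standard fixed point formula for involutions (compare [CF, KS]).

**Lemma 2.1.** *Let $C$ be finite and let $\tau$ have order 2. Let $C\times\langle\tau\rangle$ act on a closed manifold $W$, with $C$ acting freely. Suppose that $TW\cong W\times V$ equivariantly, for a representation $V$ with $V^\tau\neq V$. If $\langle W^\tau\rangle_C\ne0$, then there is $a\in C$ of order 2 with*
$$\langle W^{a\tau}\rangle_{Z_C(a)}\neq0 .$$

*Proof.* Put $Q=W/C$ and $d=\dim V^\tau<\dim W$. If $\tau x=ax$ with $a\in C$, then $a$ is unique and $a^2=1$. Hence
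$$Q^\tau=\coprod_a Q_a,\qquad Q_a=W^{a\tau}/Z_C(a),$$
where $a$ runs over representatives of the conjugacy classes with $a^2=1$.

The normal bundle $\nu_a$ of $Q_a$ is associated with the representation of $Z_C(a)$ on the $(-1)$-eigenspace of $a\tau$ in $V$. If $r_a$ is its rank, its $\tau$-equivariant Euler class is
$$e_a=\sum_i w_i(\nu_a)\,t^{r_a-i}\in H^*(Q_a)[t].$$
The coefficients of $e_a$ are pulled back from $BZ_C(a)$.

Let $u\in H^d(BC)$. The principal $C$-bundle $W\times_\tau S^\infty\to Q\times_\tau S^\infty$ pulls $u$ back to a class $\tilde u\in H^d_{\langle\tau\rangle}(Q)$. On $Q_a\times\mathbb{RP}^\infty$, the classifying map of this bundle factors as
$$Q_a\times\mathbb{RP}^\infty\to BZ_C(a)\times B(\mathbb Z/2)\to BC,$$
where the second map is induced by $(g,j)\mapsto ga^j$. So $\tilde u|_{Q_a}$ is a polynomial in $t$ whose coefficients are pulled back from $BZ_C(a)$. For $a=1$ it is just the pullback of $u$.

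By Borel's localization theorem, restriction to $Q^\tau$ is an isomorphism after inverting $t$. The Gysin map of $i_a\colon Q_a\to Q$ satisfies $i_a^*i_{a!}(z)=e_az$. Therefore $\tilde u=\sum_a i_{a!}(\tilde u|_{Q_a}/e_a)$. Since $d<\dim Q$, integration over $Q$ gives
$$0=\sum_a\int_{Q_a}\frac{\tilde u|_{Q_a}}{e_a}\qquad\text{in }\mathbb F_2[t,t^{-1}].$$
The term for $a=1$ is $u(\langle W^\tau\rangle_C)\,t^{-r_1}$, which is nonzero for a suitable $u$. The term for any $a$ vanishes if $\langle W^{a\tau}\rangle_{Z_C(a)}=0$. The lemma follows. ∎

### Models

A **model** is a triple $(X,G,N)$ with the following properties:

* $G$ is a connected Lie group.
* $N\neq1$ is a closed, connected, simply connected, nilpotent normal subgroup of $G$.
* $X$ is a closed manifold, possibly disconnected, with a smooth right $G$-action that has discrete stabilizers and open orbits.
* All $N$-orbits in $X$ are compact.

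We write $\mathfrak g$ and $\mathfrak n$ for the Lie algebras. A finite group $H$ acts **affinely** on the model if it acts on $X$, and acts on $G$ by automorphisms preserving $N$, so that $h(xg)=h(x)h(g)$. These actions need not be faithful.

We use three standard facts.

**(F1)** The $G$-action gives an $H$-equivariant trivialization $TX\cong X\times\mathfrak g$. Let $S\le H$, and let $G_S$ be the identity component of $G^S$. At a point $x\in X^S$, the chart $v\mapsto x\exp v$ is $S$-equivariant. So $X^S$ is a closed submanifold with tangent bundle $X^S\times\mathfrak g^S$, and its components are $G_S$-orbits.

**(F2)** Each stabilizer meets $N$ in a cocompact lattice, so it has discrete image in $G/N$. Thus $B=X/N$ is a closed manifold on which $G/N$ acts with discrete stabilizers and open orbits. The map $X\to B$ is a fibre bundle, and (F1) also applies to $B$.

**(F3)** (Mal'cev; see [Ra, Ch. II].) For $x\in X$, let $\mathfrak n_{\mathbb Q}(x)$ be the $\mathbb Q$-span of $\log N_x$, where $N_x$ is the stabilizer of $x$ in $N$. This is a rational form of the Lie algebra $\mathfrak n$. The set $\exp\mathfrak n_{\mathbb Q}(x)$ is a subgroup of $N$ whose adjoint action preserves $\mathfrak n_{\mathbb Q}(x)$. Call a subspace *rational at $x$* if it is spanned by elements of $\mathfrak n_{\mathbb Q}(x)$. If a subalgebra $\mathfrak h$ is rational at $x$, then $N_x\cap\exp\mathfrak h$ is cocompact in $\exp\mathfrak h$.

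The rational form depends on $x$. The next lemma controls this dependence.

**Lemma 2.2.** *Let an elementary abelian 2-group $S$ act affinely on a model, and let $\mathfrak c$ be the centralizer of $\mathfrak n^S$ in $\mathfrak n$. Then $\mathfrak n^S$ and $\mathfrak c$ are rational at every $y\in X^S$. If $y,y'\in X^S$ lie in the same $N$-orbit, then*
$$\mathfrak c\cap\mathfrak n_{\mathbb Q}(y)=\mathfrak c\cap\mathfrak n_{\mathbb Q}(y').$$

*Proof.* The first claim holds because $S$ preserves $\mathfrak n_{\mathbb Q}(y)$.

Put $R=\exp\mathfrak n_{\mathbb Q}(y)$, and write $y'=yn$ with $n\in N$. For $s\in S$ we have $y\,s(n)=yn$, so $s(n)n^{-1}\in N_y\subset R$. Thus the coset $Rn$ is $S$-invariant.

We claim that $Rn$ contains an $S$-fixed point. Suppose that $m\in Rn$ is fixed by a subgroup $S_1\le S$, and let $s\in S$. The element $s(m)m^{-1}\in R$ is fixed by $S_1$ and inverted by $s$. The same is true of its unique square root $q\in R$. Then
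$$s(qm)=q^{-1}q^2m=qm,$$
so $qm\in Rn$ is fixed by both $S_1$ and $s$. The claim follows by induction.

Hence $n=rm$ with $r\in R$ and $m\in N^S=\exp\mathfrak n^S$. Since $N_{y'}=n^{-1}N_yn$, we get $\mathfrak n_{\mathbb Q}(y')=\operatorname{Ad}(m^{-1})\mathfrak n_{\mathbb Q}(y)$. Finally, $\operatorname{Ad}(m)$ is the identity on $\mathfrak c$. ∎

## 3. The vanishing theorem

**Theorem 3.1.** *Let $C$ be a finite 2-group and $S$ a finite elementary abelian 2-group. Let $C\times S$ act affinely on a model $(X,G,N)$. If $C$ acts freely on $X$ and faithfully on $\mathfrak n$, then $\langle X^S\rangle_C=0$.*

We only need the case $S=1$, but the induction requires the general statement.

*Proof.* Suppose the theorem is false. Choose a counterexample whose *complexity*
$$\big(\,|C|,\ \dim(\mathfrak g/\mathfrak n)^S,\ \dim\mathfrak g^S\,\big)$$
is lexicographically least. The complexity does not involve $\dim X$ or $|S|$. Put
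$$Y=X^S,\qquad \mathfrak y=\mathfrak g^S,\qquad \mathfrak n_0=\mathfrak n^S,\qquad B=X/N .$$

### Step 0. We may assume that $B$ is connected and $\mathfrak g=\mathfrak y+\mathfrak n$.

For a component $B_\alpha$ of $B^S$, let $X_\alpha$ be its preimage in $X$, and let $C_\alpha$ be its stabilizer in $C$. The class $\langle Y\rangle_C$ is the sum of the images of the classes $\langle X_\alpha^S\rangle_{C_\alpha}$, taken over representatives of the $C$-orbits of components. So one of these classes is nonzero.

The group $G_SN$ is the preimage of the identity component of $(G/N)^S$. By (F1) and (F2), the triple $(X_\alpha,G_SN,N)$ is a model with an affine action of $C_\alpha\times S$. It is a counterexample of no greater complexity, and we replace our counterexample by it.

### Step 1. Choice of commuting directions.

Define
$$\Omega=\{c\in Z(C): c^2=1\text{ and }c\text{ acts trivially on }B\}.$$
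By (F1) for $B$, the group $\Omega$ acts trivially on $\mathfrak g/\mathfrak n=\mathfrak y/\mathfrak n_0$.

Let $\mathfrak c$ be the centralizer of $\mathfrak n_0$ in $\mathfrak n$. It is nonzero because it contains the centre of $\mathfrak n$. Call a subspace of $\mathfrak c$ *admissible* if it is invariant under $C\times S$ and under $\operatorname{ad}\mathfrak y$, and is rational at every point of $Y$.

The space $\mathfrak c$ is admissible, by Lemma 2.2 and because $\mathfrak n_0$ is an ideal of $\mathfrak y$. The centralizer in $\mathfrak c$ of an admissible subspace is admissible.

Every joint eigenspace of $S\times\Omega$ in an admissible subspace is also admissible. There are three points to check.

* The group $C\times S$ commutes with $S\times \Omega$.
* For $h\in S\times\Omega$ and $w\in\mathfrak y$ we have $hw-w\in\mathfrak n_0$, and $\mathfrak n_0$ centralizes $\mathfrak c$. So $\operatorname{ad}w$ commutes with $h$ on $\mathfrak c$.
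* For $h\in S\times\Omega$ and $y\in Y$, the points $y$ and $hy$ of $Y$ lie in one $N$-orbit, and $h\,\mathfrak n_{\mathbb Q}(y)=\mathfrak n_{\mathbb Q}(hy)$. By Lemma 2.2, $h$ preserves $\mathfrak c\cap\mathfrak n_{\mathbb Q}(y)$.

We now construct nonzero admissible subspaces $U_1,\dots,U_k$, with $k\geq1$, such that:

1. $S$ and $\Omega$ act on $U_i$ by characters $\psi_i\colon S\to\{\pm1\}$ and $\chi_i\colon\Omega\to\{\pm1\}$;
2. $[U_i,U_j]=0$ for $i\ne j$;
3. $C$ acts faithfully on $\mathfrak n_0+U_1+\dots+U_k$.

Let $U_1$ be any nonzero joint eigenspace of $S\times\Omega$ in $\mathfrak c$. Suppose that $U_1,\dots,U_j$ have been chosen and that $C$ is not faithful on $\mathfrak n_0+U_1+\dots+U_j$. The kernel is a nontrivial normal subgroup of a 2-group, so it contains a central involution $c$ of $C$.

Since $C$ is faithful on $\mathfrak n$, the $(-1)$-eigenspace of $c$ in $\mathfrak n$ is nonzero. The Lie algebra $\mathfrak n^c$ acts nilpotently on this eigenspace, so it kills a nonzero vector there, by Engel's theorem. Now $\mathfrak n^c$ contains $\mathfrak n_0,U_1,\dots,U_j$. Hence $c$ acts nontrivially on the centralizer of $U_1+\dots+U_j$ in $\mathfrak c$.

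Let $U_{j+1}$ be a joint eigenspace of $S\times\Omega$ in this centralizer on which $c$ acts nontrivially. The kernel has become strictly smaller, so the process stops.

Since $U_i\subset\mathfrak c$ is admissible and $\psi_i^2=1$, we have
$$[\mathfrak y,U_i]\subset U_i,\qquad [\mathfrak n_0,U_i]=0,\qquad [U_i,U_i]\subset\mathfrak n_0,\qquad [U_i,U_j]=0\ \ (i\ne j).\tag{3.1}$$

### Step 2. A new model containing $Y$.

Let $P=\{\pm1\}^k$. Consider the Cartesian powers $\prod_PX$, $\prod_PG$ and $\prod_P\mathfrak g$, and write $\Delta$ for each diagonal embedding. The group $C$ acts diagonally on these powers.

Let $\tau_i$ permute the factors by changing the $i$-th sign of the index $\varepsilon\in P$. Put $T=\langle\tau_1,\dots,\tau_k\rangle\cong(\mathbb Z/2)^k$. The actions of $C$ and $T$ commute.

For $u\in U_i$ put $\hat u=(\varepsilon_iu)_{\varepsilon\in P}$, and let $\hat U_i$ be the space of these vectors. Define
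$$\mathfrak g'=\Delta\mathfrak y\oplus\hat U_1\oplus\dots\oplus\hat U_k,\qquad
\mathfrak n'=\Delta\mathfrak n_0\oplus\hat U_1\oplus\dots\oplus\hat U_k .$$
The sums are direct because the functions $1,\varepsilon_1,\dots,\varepsilon_k$ on $P$ are linearly independent. This holds even if some $U_i$ lies in $\mathfrak n_0$.

By (3.1) and $\varepsilon_i^2=1$, the space $\mathfrak g'$ is a Lie subalgebra and $\mathfrak n'$ is a nilpotent ideal in it. Both are $C\times T$-invariant. The involution $\tau_i$ acts by $-1$ on $\hat U_i$ and by $+1$ on all other summands.

Let $G'$ be the connected Lie subgroup with Lie algebra $\mathfrak g'$, and let $N'=\exp\mathfrak n'$. Then $N'$ is closed, simply connected and normal, and $G'=\Delta(G_S)N'$. Put
$$X'=\Delta(Y)\,G'=\Delta(Y)\,N'\subset\textstyle\prod_PX .$$
Distinct summands of $\mathfrak n'$ commute, and $\exp\mathfrak n_0$ preserves $Y$. Hence every $x\in X'$ can be written as
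$$x=\Delta(y)\exp(v_1)\cdots\exp(v_k),\qquad y\in Y,\ v_i\in\hat U_i .\tag{3.2}$$
The $v_i$ commute with each other, so
$$\tau_ix=x\exp(-2v_i).\tag{3.3}$$

*The triple $(X',G',N')$ is a model.* Let $y\in Y$. The subalgebra $\mathfrak n'\subset\prod_P\mathfrak n$ is rational at $\Delta(y)$. So the stabilizer $L$ of $\Delta(y)$ in $N'$ is cocompact, by (F3). It follows that all $N'$-orbits in $X'$ are compact.

The stabilizer $D$ of $y$ in $G_S$ is cocompact, by (F1). Write $G_S=DK_1$ and $N'=LK_2$ with $K_1,K_2$ compact. Then
$$G'=\Delta(D)\,N'\,\Delta(K_1)=\Delta(D)\,L\,K_2\,\Delta(K_1).$$
Thus the stabilizer of $\Delta(y)$ in $G'$, which is discrete, is cocompact. Its orbit is therefore a compact embedded submanifold. Since $Y$ has finitely many components, $X'$ is a finite union of such orbits.

The group $C\times T$ acts affinely on this model. The group $C$ acts freely on $X'$, and it acts faithfully on $\mathfrak n'$ by property 3.

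*We have $(X')^T=\Delta(Y)$.* Suppose that the point (3.2) is $T$-fixed, and write $v_i=\hat u_i$. Then all its coordinates $y\prod_i\exp(\varepsilon_iu_i)$ equal one point $z\in X$. For $s\in S$,
$$sz=y\prod_i\exp(\psi_i(s)u_i)$$
is one of these coordinates. So $sz=z$, and $z\in Y$. The reverse inclusion is clear. In particular,
$$\langle (X')^T\rangle_C\neq0 .\tag{3.4}$$

### Step 3. Modifying the involutions one at a time.

Let $E$ be the subgroup of $\Omega$ that acts trivially on $\mathfrak y$. By property 3,
$$\text{for each }c\in E\setminus\{1\}\text{ there is an }i\text{ with }\chi_i(c)=-1.\tag{3.5}$$
For $c\in E$ put
$$t_c=c\prod_{i:\ \chi_i(c)=-1}\tau_i\ \in C\times T .$$
The map $c\mapsto t_c$ is a homomorphism. Each $t_c$ acts trivially on $\mathfrak g'$, so it commutes with the right action of $G'$ on $X'$. Also, $t_c$ and $c$ agree on $\Delta(Y)$.

For $\mathbf c=(c_1,\dots,c_k)\in E^k$, let $Y(\mathbf c)\subset X'$ be the common fixed set of the commuting involutions
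$$\rho_i=\tau_i\,t_{c_i},\qquad 1\le i\le k .$$

**Claim.** *Suppose that $\langle Y(\mathbf c)\rangle_C\ne0$ and $c_j=1$. Then $c_j$ can be replaced by a nontrivial element of $E$, with the other entries unchanged, so that the class remains nonzero.*

*Proof of the claim.* Let $W$ be the common fixed set of the $\rho_i$ with $i\ne j$. By (F1),
$$TW\cong W\times(\Delta\mathfrak y\oplus\hat U_j),$$
equivariantly for $C\times\langle\tau_j\rangle$. Moreover $W^{\tau_j}=Y(\mathbf c)$ and $\hat U_j\ne0$. Lemma 2.1 gives $a\in C$ of order 2 with
$$\langle W^{a\tau_j}\rangle_{Z_C(a)}\ne0 .$$

The set $W^{a\tau_j}$ is the fixed set in $X'$ of the elementary abelian group
$$S'=\langle\, a\tau_j,\ \rho_i\ (i\ne j)\,\rangle\le C\times T ,$$
which commutes with $Z_C(a)$. Thus the action of $Z_C(a)\times S'$ on $(X',G',N')$ is another counterexample to the theorem. Its complexity is
$$\big(\,|Z_C(a)|,\ \ \dim(\mathfrak y/\mathfrak n_0)^a,\ \ \dim\mathfrak y^a+\dim\hat U_j^{\,a\tau_j}\,\big).\tag{3.6}$$
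By minimality, $a$ is central in $C$ and acts trivially on $\mathfrak y/\mathfrak n_0=\mathfrak g/\mathfrak n$.

Pick $x\in W^{a\tau_j}$ and write it as in (3.2). Then
$$ax=\tau_jx=x\exp(-2v_j).$$
All coordinates of $x$ have the same image in $B$, and $a$ fixes that image. By (F1), $B^a$ is a nonempty closed submanifold of full dimension in the connected manifold $B$. So $B^a=B$, and $a\in\Omega$.

If $\chi_j(a)=-1$, then
$$a\big(x\exp(-v_j)\big)=x\exp(-2v_j)\exp(v_j)=x\exp(-v_j),$$
which contradicts freeness. So $\chi_j(a)=1$, and the third entry of (3.6) is $\dim\mathfrak y^a$. Minimality now forces $\mathfrak y^a=\mathfrak y$. That is, $a\in E$.

Let $J=\{i:\chi_i(a)=-1\}$. This set does not contain $j$. Put $c_j'=a\prod_{i\in J}c_i\in E$. Then
$$a\tau_j\prod_{i\in J}\rho_i=\tau_j\,t_a\prod_{i\in J}t_{c_i}=\tau_j\,t_{c_j'} .$$
Hence $W^{a\tau_j}=Y(c_1,\dots,c_j',\dots,c_k)$, and this manifold has nonzero class.

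Finally, if $c'_j=1$, then $x$ would be fixed by both $\tau_j$ and $a\tau_j$, and hence by $a$. So $c_j'\neq1$. This proves the claim.

By (3.4), we may start from $\mathbf c=(1,\dots,1)$ and apply the claim for $j=1,\dots,k$. We obtain $\mathbf c\in E^k$ with **every $c_i\neq1$ and $Y(\mathbf c)\ne\emptyset$**.

### Step 4. A fixed point.

Take $x\in Y(\mathbf c)$ and write it as in (3.2). By (3.3),
$$t_{c_i}x=\tau_ix=x\exp(-2v_i).$$
The map $t_{c_i}$ commutes with the $G'$-action, and $v_1,\dots,v_k$ commute. Therefore
$$t_{c_i}\Delta(y)=\Delta(y)\exp(-2v_i),\qquad 1\le i\le k.\tag{3.7}$$

Form a directed graph on $\{1,\dots,k\}$, with loops allowed, by drawing an arrow $i\to j$ when $\chi_j(c_i)=-1$. By (3.5), every vertex has an outgoing arrow. So the graph contains a directed cycle.

Let $I$ be the vertex set of a shortest directed cycle. An arrow between vertices of $I$ that is not on the cycle would produce a shorter cycle. So each $j\in I$ receives exactly one arrow from $I$. Put
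$$c=\prod_{i\in I}c_i,\qquad v=\sum_{i\in I}v_i .$$
Then $\chi_j(c)=-1$ for every $j\in I$. In particular $c\ne1$ and $cv=-v$.

Composing the identities (3.7) for $i\in I$ gives
$$c\,\Delta(y)=t_c\,\Delta(y)=\Delta(y)\exp(-2v).$$
Consequently
$$c\big(\Delta(y)\exp(-v)\big)=\Delta(y)\exp(-2v)\exp(v)=\Delta(y)\exp(-v).$$
This contradicts the freeness of the action of $C$ on $X'$, and proves Theorem 3.1. ∎

## 4. Proofs of Theorems A and B

**Proof of Theorem B.** Write $M=\Gamma\backslash G$ as in Section 1. Put $\Lambda=\Gamma\cap G$ and $X=\Lambda\backslash G$, and let $N$ be the nilradical of $G$. By Mostow's theorem [Ra, Ch. III], $\Lambda\cap N$ is a cocompact lattice in $N$. So $(X,G,N)$ is a model.

The group $F\cong\Gamma/\Lambda$ acts freely on $X$ with quotient $M$. The class of $(b,f)\in\Gamma$ acts by $\Lambda g\mapsto\Lambda\, b f(g)$, so the action is affine.

The action of $F$ on $\mathfrak n$ is faithful. Indeed, suppose that $f\in F$ is the identity on $\mathfrak n$. For $w\in\mathfrak g$ and $v\in\mathfrak n$ we have $[fw,v]=f[w,v]=[w,v]$. So $fw-w$ centralizes $\mathfrak n$. The nilradical of a solvable Lie algebra contains its own centralizer, so $fw-w\in\mathfrak n$. Thus $(f-1)^2=0$ on $\mathfrak g$. Since $f$ has finite order, $f=1$.

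Let $C$ be a Sylow 2-subgroup of $F$. Theorem 3.1 with $S=1$ gives $\langle X\rangle_C=0$. The covering $X/C\to M$ has odd degree, so $\langle X\rangle_C$ maps to $h_*[M]$ in $H_n(BF)$. Hence $h_*[M]=0$.

By (F1), $TM=X\times_F\mathfrak g$ is pulled back from $BF$. So every class
$$w_{i_1}(M)\cdots w_{i_r}(M)\,h^*u,\qquad u\in H^*(BF),$$
lies in the image of $h^*$, and vanishes on $[M]$. These characteristic numbers determine the unoriented bordism class of $(M,h)$ [CF, Theorem 17.2]. Therefore $(M,h)$ bounds.

The finite cover $X$ is parallelizable, so the rational Pontryagin classes of $M$ vanish. If $M$ is oriented, its Stiefel–Whitney and Pontryagin numbers are thus all zero. It is then an oriented boundary by Wall's theorem [Wa]. ∎

**Proof of Theorem A.** For almost flat manifolds, the theorem follows directly from Theorem B and [Gr, Ru].

In general, let $M$ be closed and aspherical, with virtually solvable fundamental group $\Gamma$. Then $\Gamma$ is torsion-free. It is virtually polycyclic, because solvable Poincaré duality groups are polycyclic [B].

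Every torsion-free virtually polycyclic group embeds as a discrete cocompact subgroup of some $G\rtimes F$, with $G$ connected, simply connected and solvable and $F\le\operatorname{Aut}(G)$ finite [Wi]. So $M$ is homotopy equivalent to an infra-solvmanifold.

Stiefel–Whitney numbers are homotopy invariants, by Wu's formula. By Theorem B they vanish for $M$. Hence $M$ bounds, by Thom's theorem. ∎

## 5. Spin and oriented bordism

### Proof of Theorem D

We use two known results.

First, let $M=\Gamma\backslash\mathbb R^n$ be a closed oriented flat manifold with translation lattice $\Lambda$. Its spin structures correspond to the homomorphisms $\varepsilon\colon\Gamma\to\operatorname{Spin}(n)$ that lift the holonomy representation. Miatello and Podestá [MP, Theorem 3.2(iii)] proved that if the holonomy group is $(\mathbb Z/2)^m$ and $\varepsilon|_\Lambda=1$, then the complex Dirac operator $D$ satisfies
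$$\dim_{\mathbb C}\ker D=2^{\lfloor n/2\rfloor-m}.\tag{5.1}$$

Second, the spin bordism invariant $\alpha(M)\in\mathbb Z/2$ equals $\dim_{\mathbb C}\ker D$ modulo 2 when $n\equiv1\pmod8$. It equals $\frac12\dim_{\mathbb C}\ker D$ modulo 2 when $n\equiv 2\pmod 8$ [AS, H].

Write $n=2m+1$ or $n=2m+2$, where $m$ is a positive multiple of 4. It suffices to construct a flat spin $n$-manifold with holonomy group $(\mathbb Z/2)^m$ such that *every* spin structure is trivial on $\Lambda$. Formula (5.1) then gives $\dim\ker D=1$ or $2$ respectively, so $\alpha=1$ for every spin structure.

**Construction.** Let
$$F=\{(x_1,\dots,x_m,s)\in\mathbb F_2^{m+1}:x_1+\dots+x_m=0\}\cong(\mathbb Z/2)^m .$$
A pair $(\chi,\ell)$ of linear forms on $F$ defines an action of $F$ on $\mathbb R/\mathbb Z$ by
$$\theta\mapsto(-1)^{\chi}\theta+\ell/2 .$$
An element acts without fixed points exactly when the function $q=\ell(1+\chi)$ takes the value 1 on it.

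Put $p_i=x_{i+1}(1+x_i)$, with indices taken modulo $m$. Let $F$ act on $\mathbb R^n/\mathbb Z^n$ coordinatewise, using the following $n$ pairs.

| $\chi$ | $\ell$ | $q$ | range |
|---|---|---|---|
| $0$ | $x_1$ | $x_1$ | |
| $x_i$ | $x_{i+1}$ | $p_i$ | $1\le i<m$ |
| $x_m$ | $s$ | $s(1+x_m)$ | |
| $x_i+s$ | $x_i$ | $x_is$ | $1\le i<m$ |
| $x_m+s$ | $x_1$ | $p_m+x_1s$ | |
| $0$ | $x_2$ | $x_2$ | only if $n=2m+2$ |

If the functions $q$ in the first three rows all vanish at an element of $F$, then successively $x_1=x_2=\dots=x_m=s=0$. So the action is free. The forms $\chi$ span $F^*$, so its linear part is faithful. The quotient $M=\Gamma\backslash\mathbb R^n$ is therefore a flat manifold with holonomy group $F$ and lattice $\Lambda=\mathbb Z^n$.

**The manifold is spin.** The linear part of an element of $F$ has $2\,\#\{i:x_i=1\}$ eigenvalues $-1$ if $s=0$, and $m$ such eigenvalues if $s=1$. Both numbers are divisible by 4. So $F\subset \operatorname{SO}(n)$, and every lift of an element of $F$ to $\operatorname{Spin}(n)$ has the form $\pm e_{i_1}\cdots e_{i_{4r}}$, which has square 1.

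The preimage of $F$ in $\operatorname{Spin}(n)$ is thus elementary abelian, and it splits over $F$. This gives a spin structure that is trivial on $\Lambda$.

**The $n$ functions $q$ are linearly independent on $F$.** Take a linear relation among them and restrict it to $s=0$. We get
$$\sum_j f_jx_j+\sum_{i\in\mathbb Z/m} a_ip_i=0,\qquad\text{where } f_3=\dots=f_m=0 .$$
Evaluate this at the vectors supported on $\{j,j+1\}$ and on $\{j,j+2\}$. This gives
$$a_{j-1}=f_j+f_{j+1},\qquad a_{j-1}+a_{j+1}=f_j+f_{j+2}.$$
Hence $f_{j+1}=f_{j+3}$ for all $j$. Since $f_3=f_4=0$, all $f_j$ and all $a_i$ vanish.

What remains of the relation is
$$b\,s(1+x_m)+\sum_{i<m}b_ix_is=0 .$$
Taking $s=1$ and $x=0$ gives $b=0$. Taking $s=1$ and $x$ supported on $\{i,m\}$ gives $b_i=0$.

**Every spin structure is trivial on $\Lambda$.** Two spin structures differ by a homomorphism $\delta\colon\Gamma\to\mathbb F_2$. Let $q_1,\dots,q_n$ be the functions in the table, and let $\lambda_1,\dots,\lambda_n$ be the standard basis of $\Lambda$.

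If $\gamma\in\Gamma$ maps to $z\in F$, then $\gamma^2$ is the translation by an integer vector congruent to $(q_1(z),\dots,q_n(z))$ modulo 2. So
$$0=\delta(\gamma^2)=\sum_\nu\delta(\lambda_\nu)\,q_\nu(z)\qquad\text{for all }z\in F .$$
By linear independence, $\delta|_\Lambda=0$. This proves Theorem D. ∎

### The holonomy map in oriented bordism

The last example shows that the homological statement in Theorem B fails with coefficients in $\mathbb Z$ or $\mathbb Z/3$.

**Proposition 5.1.** *There is an oriented almost flat 3-manifold with holonomy group $\mathbb Z/3$ such that $h_*[M]$ generates $H_3(B\mathbb Z/3;\mathbb Z)\cong\mathbb Z/3$. In particular, $[M,h]\neq0$ in $\Omega_3^{SO}(B\mathbb Z/3)$.*

*Proof.* Let $\omega=e^{2\pi i/3}$. The group $F=\langle\omega\rangle$ acts on $\mathbb C/\mathbb Z[\omega]$ with three fixed points, one of which is $0$. Let $L$ be the line bundle of the divisor $(0)$. The natural lift of the action to $L$ has weights $\omega,1,1$ at the fixed points. Twist it by a character so that the weights become $\omega^2,\omega,\omega$.

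Give $L$ an invariant Hermitian metric of constant curvature. Its unit circle bundle $X$ is a Heisenberg nilmanifold. The group $F$ acts freely on $X$ by isometries of a left-invariant metric, and it rotates the base. So $M=X/F$ is almost flat with holonomy group $F$.

The action on the disc bundle has three isolated fixed points, with tangent weights $(\omega,\omega^2)$, $(\omega,\omega)$ and $(\omega,\omega)$. Remove small invariant balls around them and take the quotient. This gives an oriented bordism over $BF$ from $M$ to three lens spaces.

The lens space with weights $(\omega,\omega)$ represents a generator $\lambda$ of $H_3(BF;\mathbb Z)$. Conjugating the second coordinate shows that the lens space with weights $(\omega,\omega^2)$ represents $-\lambda$. Hence $h_*[M]=-\lambda+\lambda+\lambda=\lambda$. ∎
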